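\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\e{\varepsilon}
\def\g{\gamma}
\def\s{\sigma}
\def\z{\zeta}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\sect#1{\par\bigskip\bigskip{\bf #1}\par\nopagebreak\medskip}
\def\head#1{\par\medskip{\bf #1}\ }
\def\pf{\par{\bf Proof.}\ }
\def\qed{\ \ \ $\Box$\par\medskip}

\begin{document}
\title{\large\bf POLYNOMIAL BOUNDS ON THE NUMBER OF ZEROS OF ABELIAN INTEGRALS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Abelian integral of a form of degree $m$ over the level curves of a
polynomial of degree $d$ has $O(d^6+d^3m)$ isolated zeros on any continuous
family of real ovals, and in any triangle of the complex plane. For
$m\geq d^3$ this order is attained.
\end{abstract}

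\sect{0. Introduction.}

Let $H(x,y)$ be a real polynomial of degree at most $d$, and let $\omega$ be a
1-form whose coefficients are polynomials of degree at most $m$. By an
{\em oval} we mean a compact component of a real level curve of $H$ which
contains no critical points. Ovals come in continuous families
$\g(t)\subset\{H=t\}$. Under the perturbation $dH+\e\omega=0$, the oval
$\g(t)$ can give birth to a limit cycle only if $t$ is a zero of the Abelian
integral
\[
I(t)=\int_{\g(t)}\omega. \tag*{0.1)}
\]
Arnol'd's infinitesimal Hilbert 16th problem [Aea] asks how many isolated
zeros 0.1) can have, in terms of $d$ and $m$.

Varchenko [Var] and Khovanskii [Kh] proved that a bound exists. Grigoriev [Gr]
obtained the bound $(2/\rho)^{2^{d^{O(1)}}}$ for $m=d$. It concerns
polynomials $H$ which are {\em regular at infinity} (the highest homogeneous
part has no multiple factors), and counts zeros in a {\em simple domain} (one
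which avoids a system of disjoint rays drawn from the critical values). The
domain must lie in the unit disc, at distance at least $\rho$ from the critical
values. Binyamini, Novikov and Yakovenko [BNY] removed these restrictions and
proved the bound $2^{2^{O(d^{61})}}$. Binyamini and Dor [BD] proved a bound
$a(d)m+b(d)$, with $a(d)$ doubly exponential and $b(d)$ a tower of five
exponentials. To our knowledge these have remained the best general estimates.

In the other direction, Il'yashenko [I] showed that for $m=d$ one family of
ovals can carry a number of zeros of order $d^2$. Lundberg [L] recently reached
the order $d^4$, but for integrals of {\em rational} forms.

We prove an upper bound which is polynomial in $d$ and linear in $m$, and a
lower bound which matches it when $m\geq d^3$. The following notion covers the
real and the complex setting at once.

\head{Definition 0.1.} Let $H\in\C[x,y]$ and let $U\subset\C$ be a domain. A
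{\em family of cycles over $U$} assigns to each $t\in U$ an integral homology
class $\g(t)$ of the curve $\{H=t,\ dH\neq0\}$, in such a way that locally
$\g(t)$ is represented by a 1-cycle depending continuously on $t$.

\medskip
A branch of a continuously varying cycle in the sense of [Gr] is such a family.
A continuous family of ovals extends to such a family over a complex
neighbourhood of its interval of definition. The integral 0.1) is holomorphic
in $U$.

\head{Theorem 0.2.} {\it Let $H$ and $\omega$ have complex coefficients and
degrees at most $d$ and $m$. Let $\g(t)$ be a family of cycles over $U$. In any
closed triangle or segment contained in $U$, the number of isolated zeros of
0.1), counted with multiplicities, is}
\[
O(d^6+d^3m).
\]

\head{Corollary 0.3.} {\it The number of isolated zeros of 0.1), counted with
multiplicities, is

i) $O(d^6+d^3m)$ on any continuous family of ovals of a real polynomial $H$;

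ii) $O(d^8+d^5m)$ on all the ovals of $H$ together;

iii) $O(d^8+d^5m)$ in any simple domain, if $H$ is regular at infinity.}

\medskip
Thus the bound of [Gr] can be replaced by $O(d^8)$, and the domain may approach
the critical values and infinity.

\head{Theorem 0.4.} {\it There is a universal constant $c>0$ such that for all
$m\geq d\geq3$ there exist real $H$ and $\omega$, of degrees at most $d$ and
$m$, and one continuous family of ovals on which 0.1) changes sign at least
$c\,d^3m$ times.}

\head{Remark 0.5.} For $m\geq d^3$, the maximal number of zeros on one family
of ovals, or in a triangle, therefore has the exact order $d^3m$. We do not
determine the order for smaller $m$. For $m=d$ it lies between $d^4$ and $d^6$
(see also Remark 5.3). Nor do we know whether the extra factor $d^2$ in ii) and
iii) is needed.

\medskip
The proof of Theorem 0.2 uses neither heights of Picard-Fuchs equations nor
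quantifier elimination. It rests on the fact that the Hodge metric varies
slowly with respect to the hyperbolic metric on the set of regular values.

In section 1 we bound the number of zeros in a disc by the areas of the
associated curves of a vector function. The use of Rolle's theorem with a flag
of Wronskians is classical (cf.\ [VP]), and averaging over flags to obtain
Frenet curvatures is an idea of Novikov and Yakovenko [NY].

In section 2 we bound the total area by a Pl\"ucker formula for a slowly
varying metric. For the top Wronskian this is the count by which
Marde\v si\'c [Ma] bounded multiplicities. A related comparison of degrees with
the growth of a metric on a flat bundle appears in [EKMZ].

Section 3 deals with the long annuli which appear when singular points collide.
The decomposition of the singular set into clusters is in the spirit of [BNY].

In section 4 we apply this to Abelian integrals. The reflection in a line is
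taken from [BNY], and the treatment of short loops follows the pattern of
Borel's proof of the monodromy theorem (see [S]).

Theorem 0.4 is proved in section 5. We borrow two ideas from [L]: a root of a
pencil of polynomials whose argument swings back and forth, and a shear which
reduces degrees. What we add is a way to obtain such a root from a polynomial
form on a real oval.

Throughout, $C$ and $c$ denote positive {\em universal} constants which may
change from line to line, and $O(x)$ is a quantity of modulus at most $Cx$. The
Laplacian is denoted by $\Delta$ and the area element by $dA$. The number of
{\em distinct} zeros of $f$ on the real interval under consideration is denoted
by $Z(f)$.

\sect{1. Zeros of linear combinations and areas of associated curves.}

\head{Lemma 1.1.} {\it Let $f_1,\dots,f_r$ be linearly independent real
analytic functions on an interval, and let $D_k$ be the Wronskian of
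$f_1,\dots,f_k$. Every nontrivial real linear combination $f$ of the $f_i$
satisfies $Z(f)\leq r+3\sum_{k=1}^rZ(D_k)$.}

\pf Let $g_k$ be the Wronskian of $f_1,\dots,f_k,f$, so that $g_0=f$ and
$g_r\equiv0$. Put $D_0=1$. Jacobi's identity reads
$(g_{k-1}/D_k)'=D_{k-1}g_k/D_k^2$. If $g_k\not\equiv0$, Rolle's theorem on the
intervals between the zeros of $D_k$ gives
\[
Z(g_{k-1})\leq Z(g_k)+Z(D_{k-1})+2Z(D_k)+1.
\]
For the first $k$ with $g_k\equiv0$, the function $g_{k-1}$ is a nonzero
constant multiple of $D_k$. It remains to add the inequalities. \qed

Let $\s$ be a holomorphic function with values in $\C^r$ and with linearly
independent components. Put
\[
W_k=\s\wedge\s'\wedge\dots\wedge\s^{(k-1)},\qquad k=1,\dots,r.
\]
Fix a Hermitian norm $|\cdot|$ on $\C^r$, and with it on the exterior powers.
Where $W_r\neq0$, let $e_1,\dots,e_r$ be the Gram-Schmidt orthonormalization of
$\s,\dots,\s^{(r-1)}$. Let $h_k$ be the distance from $\s^{(k-1)}$ to the span
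of the preceding derivatives, so that $|W_k|=h_1\cdots h_k$. The
{\em curvatures} of $\s$ are $\kappa_k=h_{k+1}/h_k$, with $\kappa_r=0$. For some
scalar $a$,
\[
W_k'/|W_k|=a\,e_1\wedge\dots\wedge e_k
+\kappa_k\,e_1\wedge\dots\wedge e_{k-1}\wedge e_{k+1}. \tag*{1.1)}
\]
A nonvanishing holomorphic vector function $w$ satisfies
$\Delta\log|w|=2|w'_\perp|^2/|w|^2$, where $w'_\perp$ is the component of $w'$
orthogonal to $w$. Hence
\[
\Delta\log|W_k|=2\kappa_k^2\,dA+2\pi[W_k], \tag*{1.2)}
\]
where $[W_k]$ is the counting measure of the zeros of the vector $W_k$, with
multiplicities.

The following observation will be important. If the ratio of two norms lies in
$[1/C,C]$, then the ratio of the corresponding curvatures lies in
$[C^{-2},C^2]$, whatever $k$ and $r$ are.

\head{Lemma 1.2.} {\it Let $\s$ be defined in a disc ${\cal D}$ with real
center, and be real on the real axis. Use the standard norm on $\C^r$. On the
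middle half of the real diameter, every nontrivial real combination $f$ of the
components of $\s$ satisfies}
\[
Z(f)\leq C\sum_{k=1}^r\Big(1+\int_{\cal D}\Delta\log|W_k|\Big).
\]

\pf We may take the interval to be open. Let $\Gamma$ be an $r\times r$ matrix
of independent standard real Gaussian variables, and let $\Gamma_k$ consist of
its first $k$ rows. We shall apply Lemma 1.1 to the components of $\Gamma\s$.

Put $y=D_k/|W_k|=\det(\Gamma_ke_1,\dots,\Gamma_ke_k)$. By 1.1),
\[
y'=\kappa_k\det(\Gamma_ke_1,\dots,\Gamma_ke_{k-1},\Gamma_ke_{k+1}).
\]
Conditionally on $\Gamma_ke_1,\dots,\Gamma_ke_{k-1}$, the two determinants are
independent centered Gaussian variables with the same variance. Therefore the
expectation of $|y'|1_{\{|y|<\e\}}/2\e$ is at most $\kappa_k/\pi$. The number of
zeros of $y$ is at most the lower limit, as $\e\to0$, of the integral of this
expression. By Fatou's lemma,
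\[
\E Z(D_k)\leq Z(W_k)+\frac1\pi\int\kappa_k\,dt. \tag*{1.3)}
\]

The curve $W_k/|W_k|$ on the unit sphere of $\bigwedge^k\R^r$ has speed
$\kappa_k$. By Crofton's formula, the right hand side of 1.3) equals
$\E Z(l(W_k))$, where $l$ is a standard Gaussian linear form on
$\bigwedge^k\R^r$. For every nonzero complex vector $w$ we have
$\E\log|l(w)|=\log|w|+O(1)$. Indeed, the upper bound is Jensen's inequality,
and for the lower bound one keeps only the longer of $\Re w$ and $\Im w$.

Take a smooth function $\chi$ with values in $[0,1]$ and compact support in
${\cal D}$, equal to $1$ on our interval, with $\int|\Delta\chi|\,dA=O(1)$. Then
\[
2\pi\,\E Z(l(W_k))\leq\int\E\log|l(W_k)|\,\Delta\chi\,dA
\leq\int_{\cal D}\Delta\log|W_k|+C.
\]
Sum over $k$, and apply Lemma 1.1 with an invertible $\Gamma$ for which
$\sum Z(D_k)$ does not exceed its expectation. \qed

\sect{2. Admissible systems and the Pl\"ucker inequality.}

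Fix an integer $n\geq2$ and a number $B\geq n^2$. Let $S\subset\C$ be symmetric
with respect to the real axis, with $2\leq|S|\leq n$, and let $J$ be a component
of $\R-S$. Denote by $\lambda|dt|$ the complete metric of curvature $-1$ on
$X=\C-S$. Its area is less than $2\pi n$. By the Schwarz lemma, if a disc of
radius $\rho$ in some coordinate is mapped into $X$, then in that coordinate
$\lambda\leq2/\rho$ at the center.

\head{Definition 2.1.} An {\em admissible system} consists of two multivalued
functions on $X$. The first is a holomorphic function $\s$ with values in
$\C^r$, $1\leq r\leq n$, with linearly independent components. The second is a
smooth positive Hermitian $r\times r$ matrix $G$; we write $\|v\|^2=v^*Gv$.
Continuation along a loop must replace $(\s,G)$ by
$(T\s,(T^{-1})^*GT^{-1})$, with a constant matrix $T$. A branch on which $\s$
and $G$ are real is fixed over $J$. We require the following.

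i) If $G=1$ at a point, after a constant change of basis, then at that point
the operator norms of $\partial G$ and $\partial\bar\partial G$ are at most
$\lambda$ and $\lambda^2$, respectively.

ii) If a loop has hyperbolic length at most $1/(5n)$, then $p(T)^2=0$, where $p$
is a product of distinct cyclotomic polynomials and $\deg p\leq n$.

iii) For $k=1,\dots,r$, the single valued function $\|W_k\|$ is bounded near
infinity, and $|t-a|^{B/n}\|W_k\|$ is bounded near each $a\in S$.

\medskip
By i), along a path of hyperbolic length $\ell$ the norm of a constant vector
changes by a factor of at most $e^\ell$. Put $u_k=\log\|W_k\|$. From now on
$\kappa_k(t)$ is the curvature computed with the norm given by $G(t)$.

\head{Proposition 2.2.} {\it The measure
$\nu_k=\Delta u_k+6k\lambda^2dA$ on $X$ satisfies
\[
\nu_k\geq\kappa_k^2\,dA+2\pi[W_k],\qquad \nu_k(X)=O(B).
\]
On every disc in $\C$, the mean deviation of $u_k$ from its mean value is
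$O(B)$.}

\pf At a zero of $W_k$ of order $j$, the measure $\Delta u_k$ has an atom
$2\pi j$, and otherwise it has a smooth density. We estimate the density at a
point where $W_r\neq0$. Take this point to be $t=0$, with $G(0)=1$. Put
$P=\partial G(0)$ and $g(t)=1+Pt+\frac12\partial^2G(0)t^2$. By Taylor's formula,
\[
G=g^*\big(1+|t|^2\Omega+O_G(|t|^3)\big)g,\qquad
\Omega=\partial\bar\partial G(0)-P^*P,
\]
where the constant in the remainder depends on $G$. The norm of $\Omega$ is at
most $2\lambda^2$. Hence, with $w=(\bigwedge^kg)W_k$,
\[
\Delta u_k(0)\geq\Delta\log|w|(0)-4k\lambda^2.
\]
For $k<r$, formula 1.1) shows that the coefficient of
$e_1\wedge\dots\wedge e_{k-1}\wedge e_{k+1}$ in $w'(0)/|w(0)|$ is
$\kappa_k+e_{k+1}^*Pe_k$. So
$\Delta\log|w|(0)\geq2\max(\kappa_k-\lambda,0)^2\geq\kappa_k^2-2\lambda^2$, which
is also true for $k=r$. This proves the first inequality.

Now consider the function
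\[
v(t)=\frac{6k}{2\pi}\int_X\log\frac{|t-z|}{1+|z|}\,\lambda^2(z)\,dA(z)
+\frac Bn\sum_{a\in S}\log|t-a|,
\]
which is subharmonic in $\C$. The function $u_k+v$ has Laplacian $\nu_k$ on $X$.
By iii) it is bounded above near $S$, so it too extends to a subharmonic
function in $\C$. Both $v$ and $u_k+v$ are at most $CB\log|t|$ for large $|t|$.
Each of them is therefore, up to an additive constant, the logarithmic potential
of a positive measure of mass $O(B)$. This gives $\nu_k(X)=O(B)$. The last
assertion follows because the mean deviation of $\log|t-z|$ on a disc is bounded
by a universal constant. \qed

We put $\nu=\sum_k\nu_k$. Thus $\nu(X)=O(nB)$, and $W_r$ has $O(B)$ zeros in $X$.

\head{Corollary 2.3.} {\it Let $t_0\in J$, let $\delta=\dist(t_0,S)$, and let
${\cal D}$ be the disc $|t-t_0|<\delta/2$. A nontrivial real combination of the
components of $\s$ has $O(n+\nu({\cal D}))$ distinct real zeros with
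$|t-t_0|\leq\delta/4$.}

\pf Choose a real basis in which $G(t_0)=1$. The hyperbolic diameter of
${\cal D}$ is $O(1)$, so $c\leq G\leq C$ there. The curvatures for the constant
norm are thus $O(\kappa_k)$. Apply Lemma 1.2, formula 1.2) and Proposition 2.2.
\qed

\sect{3. A bound on the number of zeros for admissible systems.}

In this section $f$ is a nontrivial real linear combination of the components of
$\s$, for an admissible system $(\s,G)$.

\head{Theorem 3.1.} {\it The function $f$ has $O(nB)$ distinct zeros on $J$.}

\medskip
Corollary 2.3 alone does not give this, since the number of discs needed to
cross a long annulus is not bounded. In an annulus we use a coordinate $\z$ with
$t=t_0+t_1e^\z$, where $t_0$ and $t_1\neq0$ are real. A vertical strip in the
$\z$-plane is called {\em free} if it is mapped into $X$ and its real segment is
mapped into $J$. In a free strip, derivatives are taken with respect to $\z$.
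This adds to $u_k$ the harmonic function $\frac12k(k-1)\Re\z$ and a constant,
and does not change $\nu_k$.

\head{Lemma 3.2.} {\it Let $T$ be a matrix of norm $O(1)$ with $p(T)^2=0$, where
$p$ is as in Definition 2.1. Then the spectral projections of $T$ have norm at
most $e^{Cn}$.}

\pf Write $p=\prod_{q\in{\cal Q}}\Phi_q$, so that $\sum\varphi(q)\leq n$. Since
$\varphi(q)\geq\sqrt{q/2}$, we have $q\leq2n^2$ and $|{\cal Q}|=O(n^{2/3})$.
Distinct roots of unity of order at most $2n^2$ are at least $n^{-4}$ apart. Let
$z$ lie on the circle of radius $n^{-4}/2$ around an eigenvalue. Then
$cn^{-4}\leq|z^j-1|\leq C$ for $1\leq j\leq2n^2$.

The number of divisors of $q$ is $O(q^{1/4})=O(\varphi(q)^{1/2})$. The formula
$\Phi_q(z)=\prod_{j|q}(z^j-1)^{\mu(q/j)}$ and the Cauchy-Schwarz inequality give
\[
\log|p(z)|\geq-C\log n\sum_{q\in{\cal Q}}\varphi(q)^{1/2}
\geq-Cn^{5/6}\log n\geq-Cn.
\]
The matrix $p(z)^2(z-T)^{-1}$ is the value at $x=T$ of the polynomial
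$(p(z)^2-p(x)^2)/(z-x)$, and so has norm at most $e^{Cn}$. Now integrate the
resolvent over the circle. \qed

\head{Lemma 3.3.} {\it Suppose that the strip $|\Re\z|<4L$ is free, with
$L\geq16n$. Let ${\cal A}$ be the annulus $|\Re\z|<2L$ in $X$. Then on $[-L,L]$}
\[
Z(f)=O\Big(n+\nu({\cal A})+\frac{n^2(n+\log L)}{L}\Big).
\]

\pf Choose a real basis in which $G=1$ at $\z=0$. On the rectangle
$|\Re\z|\leq2L$, $0\leq\Im\z\leq2\pi$ we have $\lambda\leq1/L$. Hence
$c\leq G\leq C$ and $u_k=\log|W_k|+O(n)$ there.

Let $\s(\z+2\pi i)=T\s(\z)$. The corresponding loop has length at most
$\pi/L<1/(5n)$, and $T$ has norm $O(1)$. Write $T=T_se^{2\pi iN}$, where
$T_s=\sum\alpha E_\alpha$ is the semisimple part and $N^2=0$. By Lemma 3.2 the
projections $E_\alpha$, and hence also $N$, have norm at most $e^{Cn}$. As $\s$
is real on the real axis, $\overline T=T^{-1}$. Since $|\alpha|=1$, it follows
that the $E_\alpha$ and $N$ are real.

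{\em Choice of a point.} Let $g$ be the Green function of ${\cal A}$, normalized
by $\Delta g(\z_0,\cdot)=-2\pi\delta_{\z_0}$. For $\Re\z_0=0$, the mean of
$g(\z_0,\z)$ over either $\Im\z_0$ or $\Im\z$ is $L-|\Re\z|/2$. We can therefore
fix $\z_0\in[0,2\pi i]$ with
\[
W_r(\z_0)\neq0,\qquad\int_{\cal A}g(\z_0,\cdot)\,d\nu\leq L\,\nu({\cal A}).
\]
Harnack's inequality on the circles $\Re\z=\pm L$ and the minimum principle give
$g(\z_0,\z)\geq cL$ for $|\Re\z|\leq L$.

{\em Choice of a flag.} Among the rows of the matrices $E_\alpha$ we choose
$l_1,\dots,l_r$ such that the numbers
$D_k=\det(l_i\s^{(j-1)}(\z_0))_{i,j\leq k}$ satisfy
\[
|D_k|\geq n^{-2k}|W_k(\z_0)|. \tag*{3.1)}
\]
This is done by induction, starting from $D_0=W_0=1$. Given
$l_1,\dots,l_{k-1}$, we have $D_k=l_kv$, where $v$ is
$D_{k-1}\s^{(k-1)}(\z_0)$ plus a combination of lower derivatives. So
$|v|\geq|D_{k-1}|\,|W_k(\z_0)|/|W_{k-1}(\z_0)|$. Since $\sum E_\alpha=1$, some
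row $l_k$ satisfies $|l_kv|\geq|v|/n^2$.

Now put
\[
w_k(\z,\eta)=\det\big(l_i\,e^{(\eta-\z)N}\s^{(j-1)}(\z)\big)_{i,j\leq k}.
\]
This is a polynomial in $\eta$ of degree at most $k$, and it is real for real
$\z,\eta$. Each $l_i$ is a left eigenvector of $T_s$, so the shift
$\z\mapsto\z+2\pi i$ multiplies $w_k$ by a constant of modulus one. Thus
$\log|w_k(\cdot,\eta)|$ is single valued on the annulus.

{\em Zeros for fixed $\eta$.} Let $R=nL$ and $b=n(n+\log L)$. For real
$|\eta|\leq2R$ we have $\log|w_k|\leq u_k+Cb$ on the closure of ${\cal A}$. The
Poisson-Jensen formula for $u_k-\log|w_k|$, together with
$\Delta u_k\leq\nu_k$, gives
\[
cL\,Z(w_k(\cdot,\eta))\leq u_k(\z_0)-\log|w_k(\z_0,\eta)|+Cb
+\frac1{2\pi}\int_{\cal A}g(\z_0,\cdot)\,d\nu_k.
\]
For any $a\in\C$, the mean of $\log|\eta-a|$ over $[-2R,2R]$ is at least
$\log|\z_0-a|-C$. Also $w_k(\z_0,\z_0)=D_k$. By factoring and using 3.1), the
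mean of $\log|w_k(\z_0,\eta)|$ is therefore at least $u_k(\z_0)-Cb$. Hence
\[
\frac1R\int_{-2R}^{2R}\sum_kZ(w_k(\cdot,\eta))\,d\eta
=O\big(\nu({\cal A})+nb/L\big). \tag*{3.2)}
\]

{\em Passage to Wronskians.} For real $\xi$, the function
$D_k^\xi(x)=w_k(x,x+\xi)$ is the Wronskian of the real functions
$l_ie^{\xi N}\s$, $i\leq k$. Consider the real analytic curve $w_k(x,\eta)=0$ in
$[-L,L]\times[-2R,2R]$. The variation of a linear function along this curve is
the integral of the number of points at which it takes a given value. The
variation of $x$ is at most $2kL$, because $w_k$ has degree at most $k$ in
$\eta$. The variation of $\eta-x$ is at most the sum of those of $\eta$ and $x$.
So
\[
\int_{-R}^RZ(D_k^\xi)\,d\xi\leq\int_{-2R}^{2R}Z(w_k(\cdot,\eta))\,d\eta+2kL.
\]
By 3.2), $\sum_kZ(D_k^\xi)=O(\nu({\cal A})+nb/L+n)$ for some $\xi$. Apply
Lemma 1.1. \qed

An annulus may still be arbitrarily long. Far from the zeros of $W_r$ we use the
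equation
\[
y^{(r)}+b_1(\z)y^{(r-1)}+\dots+b_r(\z)y=0 \tag*{3.3)}
\]
whose solutions are spanned by the components of $\s$. Its coefficients are
$2\pi i$-periodic, and they are holomorphic where $W_r\neq0$.

\head{Lemma 3.4.} {\it Suppose that the disc $|\z-\z_1|<2$ lies in a free strip
and contains no zeros of $W_r$. Then $|b_j(\z_1)|\leq K^j$, where $K=CB^6$.}

\pf By Proposition 2.2, on the disc $|\z-\z_1|<1$ the mean of $|u_k-c_k|$ is
$O(B)$ for some constant $c_k$, and $\Delta u_k\geq-Cn$. Hence $u_k\leq c_k+CB$
for $|\z-\z_1|\leq1/2$. Moreover there is $\z_0$, with $|\z_0-\z_1|<0.01$, such
that $u_k(\z_0)\geq c_k-CnB$ for all $k$.

Take as a basis the orthonormalization of $\s(\z_0),\dots,\s^{(r-1)}(\z_0)$ with
respect to $G(\z_0)$. Let $D_k$ be the Wronskian of the first $k$ components of
$\s$. Then $\log|D_k(\z_0)|=u_k(\z_0)$, and $\log|D_k|\leq u_k+Cn$ for
$|\z-\z_1|<1$. Thus $|D_k|\leq e^{CnB}|D_k(\z_0)|$ for $|\z-\z_0|\leq0.4$. By
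Jensen's formula, $D_k$ has $O(nB)$ zeros $a$ with $|a-\z_0|\leq0.2$. By
Landau's lemma ([T], \S3.9),
\[
\frac{D_k'}{D_k}=\sum_a\frac1{\z-a}+O(nB)\qquad\text{for }|\z-\z_0|\leq0.1.
\]
For all $k$ together there are $O(B^2)$ such zeros. Choose a circle centered at
$\z_0$, of radius between $0.05$ and $0.08$, at distance at least $cB^{-2}$ from
all of them. Put $a_k=D_k'/D_k-D_{k-1}'/D_{k-1}$. Cauchy's estimates give
$|a_k^{(i)}|\leq(CnB^4)^{i+1}$ on this circle, for $0\leq i\leq n$.

The operator in 3.3) equals $(\partial-a_r)\cdots(\partial-a_1)$. Expanding it,
we write $b_j$ as a signed sum of at most $(2n^2)^j$ products of derivatives
$a_k^{(i)}$, with $\sum(i+1)=j$ in each product. So $|b_j|\leq(CB^6)^j$ on the
circle, and hence at $\z_1$ by the maximum principle. \qed

\head{Lemma 3.5.} {\it There is a number $\Lambda=CB^7\geq64n$ with the
following property. If the strip $x_1-\Lambda<\Re\z<x_2+\Lambda$ is free and
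contains no zeros of $W_r$, then $Z(f)\leq2n$ on $[x_1,x_2]$.}

\pf Let $\rho(\z)$ be the distance to the boundary of the strip, and let
$\rho_0\geq\Lambda$ be its maximum. Let $\beta_j$ be the constant term in the
Fourier series of $b_j$. By Lemma 3.4, $|\beta_j|\leq K^j$, and
$|b_j-\beta_j|\leq CK^je^{-\rho}$ when $\rho\geq3$. The roots $\mu_i$ of
$\mu^r+\beta_1\mu^{r-1}+\dots+\beta_r$ have modulus at most $2K$.

We first show that these roots are almost real. Write 3.3) as a system for the
vector $(y^{(j)}/K^j)_{j<r}$. On the central line of the strip its matrix has
norm $O(nK)$, and differs by $O(nKe^{-\rho_0})$ from a constant matrix $A_0$
with eigenvalues $\mu_i$. By Gronwall's inequality, its monodromy $T'$ has norm
at most $e^{CnK}$ and differs from $e^{2\pi iA_0}$ by at most
$e^{CnK-\rho_0}$. Therefore $|\det(T'-e^{2\pi i\mu_i})|\leq e^{CnKr-\rho_0}$. By
ii), the eigenvalues of $T'$ have modulus one. If $\Lambda$ is a large multiple
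of $n^2K$, it follows that $|\Im\mu_i|\leq e^{CnK-\rho_0/n}$.

Let $\tau_1\leq\dots\leq\tau_r$ be the real parts of the $\mu_i$. Put $z_0=f$ and
$z_k=z_{k-1}'-\tau_kz_{k-1}$. For $j<r$ we have
$|f^{(j)}|\leq(CK)^n\max_{k<r}|z_k|$. Comparing $\prod(\partial-\tau_k)$ with
3.3), we get $|z_r|\leq e^{CnK-\rho/n}\max_{k<r}|z_k|$ on $[x_1,x_2]$.

By symmetry it suffices to show that $f$ has fewer than $r$ zeros on the left
half of $[x_1,x_2]$. Take $x_1=0$ and put $\eta=1/(2n)$. Once $\Lambda$ is a
large enough multiple of $n^2K$, we have on the left half
\[
|z_r(x)|\leq\e\,e^{-2\eta x}\max_{k<r}|z_k(x)|,\qquad\e<\eta^n. \tag*{3.4)}
\]

Suppose that $f$ has $r$ zeros there. Rolle's theorem gives points
$\xi_1<\dots<\xi_r$ with $z_{k-1}(\xi_k)=0$. Let $w$ be a positive continuous
function on $[\xi_1,\xi_r]$ with $w'/w=\tau_k+\eta$ on $(\xi_k,\xi_{k+1})$. Let
$Y$ be the maximum of $|z_k|/w$ over this interval and over $k<r$. It is
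positive, since $f$ is a nonzero solution of 3.3). We claim that for
$k=r,\dots,0$
\[
|z_k|\leq\e Y\eta^{k-r}w\ \text{ on }[\xi_1,\xi_r],\qquad
|z_k|\leq\e Y\eta^{k-r}e^{-2\eta x}w\ \text{ on }[\xi_1,\xi_{k+1}],
\]
where $\xi_{r+1}=\xi_r$. For $k=r$ this follows from 3.4). To pass from $k$ to
$k-1$, use
\[
z_{k-1}(x)=\int_{\xi_k}^xe^{\tau_k(x-s)}z_k(s)\,ds.
\]
For $s$ between $\xi_k$ and $x$ we have
$e^{\tau_k(x-s)}w(s)\leq e^{\eta(s-x)}w(x)$. For $x\geq\xi_k$ insert the first
estimate and use $\int_{-\infty}^xe^{\eta(s-x)}ds=1/\eta$. For $x\leq\xi_k$
insert the second and use
$\int_x^\infty e^{\eta(s-x)-2\eta s}ds=e^{-2\eta x}/\eta$. This proves the
claim. It implies $Y\leq\e\eta^{-r}Y<Y$, a contradiction. \qed

{\bf Proof of Theorem 3.1.} Put $\delta(t)=\dist(t,S)$. For each nonempty
symmetric subset $P\subset S$, let $c_P$ be the real part of one of its points.
Let $r_P$ be the diameter of $P$, and let $R_P=\dist(c_P,S-P)\leq\infty$. Call
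$P$ a {\em cluster} if $R_P>100r_P$. Two clusters are nested or disjoint, so
there are fewer than $2n$ of them.

The annulus $r_P<|t-c_P|<R_P$ lies in $X$. Call its part
$10r_P<|t-c_P|<R_P/10$ the {\em core} ${\cal A}_P$. For $t\in{\cal A}_P$ we have
$P=\{a\in S:|a-t|\leq2\delta(t)\}$, so the cores are pairwise disjoint. The
{\em depth} $\rho$ of a point of the annulus is the distance from
$\log|t-c_P|$ to $\{\log r_P,\log R_P\}$.

We use the following covering fact. Let $L$ be a positive $\frac14$-Lipschitz
function on an interval. Any subset of the interval can be covered by intervals
of radius $L(x_i)$, centered at points $x_i$ of the subset, such that the
intervals of radius $L(x_i)/10$ are disjoint and those of radius $2L(x_i)$ have
overlap $O(1)$. Indeed, a maximal disjoint family will do.

{\em Points outside the cores or of depth less than $64n$.} Let $t\in J$, and let
$a\in S$ be nearest to $t$. Suppose that no $a'\in S$ satisfies
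$\delta(t)/100\leq|a'-a|\leq100\delta(t)$. Then the set
$P=\{a'\in S:|a'-a|<\delta(t)/100\}$ contains $\bar a$, since
$|\bar a-a|\leq2\delta(t)$. It follows that $P$ is a cluster and
$t\in{\cal A}_P$.

Thus, outside the cores, $\delta(t)=|t-a|$ is comparable with $|a-a'|$ for one of
at most $n^2$ pairs $a,a'$. Cover the points under consideration using
$L=\delta/4$. Each pair accounts for $O(1)$ intervals, and each cluster for
$O(n)$ intervals. So there are $O(n^2)$ intervals, and by Corollary 2.3 they
contain $O(n^3+\nu(X))=O(nB)$ zeros.

{\em Points of depth at least $64n$.} Fix a cluster $P$ and one of the two real
segments of its annulus, supposing that it lies in $J$. Use the coordinate $\z$.
Let $Z_P$ be the number of zeros of $W_r$ in ${\cal A}_P$. Call a point of the
segment {\em good} if its depth exceeds $4\Lambda$ and its distance from the real
part of every zero of $W_r$ exceeds $\Lambda$. The good points form at most
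$Z_P+1$ intervals. By Lemma 3.5 they contain $O(n(Z_P+1))$ zeros of $f$.

Cover the remaining points of depth at least $64n$ using
$L=\min(\rho/4,\Lambda)$, and apply Lemma 3.3 to each interval. There are $O(1)$
intervals of each dyadic size between $16n$ and $\Lambda$, and $O(Z_P+1)$ more
with $L=\Lambda$. The terms $n^2(n+\log L)/L$ add up to $O(n^2+Z_P)$. Altogether
this part of the segment contains
\[
O\big(n^2+n\log\Lambda+nZ_P+\nu({\cal A}_P)\big)
\]
zeros. Summing over the clusters and using Proposition 2.2, we get
$O(n^3+n^2\log B+nB)=O(nB)$. \qed

\sect{4. Abelian integrals give rise to admissible systems.}

Let $d\geq4$. Call $H$ {\em generic} if it has degree $d$, is regular at
infinity, and has $(d-1)^2$ distinct critical values. Such polynomials form a
dense open subset of the space of complex polynomials of degree at most $d$. Fix
a generic $H$, with set of critical values $\Sigma$.

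We use the following standard facts ([AGV], Chapter 10; [IY], \S26). The
projective closures $C_t$ of the level curves form a holomorphic family of smooth
curves of genus $g=(d-1)(d-2)/2$ over $\C-\Sigma$. Near $a\in\Sigma$,
\[
\int_{\g(t)}\omega=\phi_\g(t)+\langle\g,\delta_a\rangle\,\phi(t)\log(t-a),
\tag*{4.1)}
\]
where $\delta_a$ is the vanishing cycle, $\phi_\g$ and $\phi$ are holomorphic at
$a$, and $\phi$ does not depend on $\g$. In sectors at infinity the integrals grow
no faster than $|t|^{(m+1)/d}$, as one sees by rescaling $x$ and $y$ by $t^{1/d}$.

In particular, integrals over small loops around the points at infinity are
polynomials of degree at most $(m+1)/d$. Put $s=\lfloor(m+1)/d\rfloor+1$. The
$s$-th derivative of 0.1) then depends only on the class of $\g(t)$ in
$H_1(C_t,\Z)$, and so defines an element of $H^1(C_t,\C)$. In a continuously
varying integral basis, this element is a multivalued holomorphic vector
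$\s_0(t)\in\C^{2g}$. Let $G_0(t)$ be the matrix, in the same basis, of the Hodge
norm, that is, the $L^2$ norm of the harmonic representative. The matrix $G_0$ is
real.

The next lemma is a standard consequence of the Schwarz lemma (cf.\ [S]). We
include the computation because the constants must not depend on $g$.

\head{Lemma 4.1.} {\it The matrix $G_0$ satisfies condition i) of Definition 2.1
for the hyperbolic metric of $\C-\Sigma$.}

\pf Uniformize $\C-\Sigma$ by the unit disc, with the given point at the origin,
where $\lambda=2$. Take an orthonormal basis of $H^{1,0}$ at that point together
with its conjugate. In the resulting coordinates $(a,b)\in\C^g\times\C^g$, the
constant Hermitian form $q(\alpha)=i\int\alpha\wedge\bar\alpha$ equals
$|a|^2-|b|^2$.

The space $H^{1,0}$ varies holomorphically, and $q$ is positive on it. So it is
the graph $b=Ya$ of a matrix $Y$ which is holomorphic in the disc, has norm less
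than one, and vanishes at the origin. Thus $Y'(0)$ has norm at most one. The
square of the Hodge norm is $2q(\Pi\alpha)-q(\alpha)$, where $\Pi$ is the
$q$-orthogonal projection onto $H^{1,0}$. Explicitly, it is
\[
2(a-Y^*b)^*(1-Y^*Y)^{-1}(a-Y^*b)-|a|^2+|b|^2.
\]
Up to terms of third order in $Y$, this equals
\[
|a|^2+|b|^2-4\Re(b^*Ya)+2|Ya|^2+2|Y^*b|^2.
\]
Hence $\partial G_0$ and $\partial\bar\partial G_0$ have norm at most $2$ at the
origin. \qed

\head{Lemma 4.2.} {\it If a loop in $\C-\Sigma$ has hyperbolic length
$\ell<\log2/(12g-12)$, then its monodromy $T$ on $H^1(C_t,\Z)$ satisfies
$(T^q-1)^2=0$ for some $q\geq1$.}

\pf The family defines a holomorphic map from the universal covering of
$\C-\Sigma$ to Teichm\"uller space. By Royden's theorem [R], the Teichm\"uller and
Kobayashi metrics coincide. So the mapping class $F$ of the loop has an
$e^\ell$-quasiconformal representative on $C_t$. By Wolpert's lemma ([FM],
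Chapter 12), $F$ multiplies the lengths of simple closed geodesics by at most
$e^\ell$.

Suppose that the Nielsen-Thurston decomposition of $F$ ([FM], Chapter 13) has a
pseudo-Anosov piece, of genus $g'$ with $n'$ punctures and of Euler
characteristic $\chi$. Let $j$ be its period, so that $j|\chi|\leq2g-2$. Let
$\theta$ be the stretch factor of $F^j$ on it. Since $\theta$ is the growth rate
of lengths of curves in the piece ([FM], Chapter 14), $\log\theta\leq j\ell$. On
the other hand, by Penner's theorem [P],
\[
\log\theta\geq\frac{\log2}{12g'-12+4n'}\geq\frac{\log2}{6|\chi|}.
\]
Thus $\ell\geq\log2/(12g-12)$, contrary to the assumption.

Hence some power $F^q$ is a product of powers of Dehn twists about disjoint
curves. The Picard-Lefschetz formula gives $(T^q-1)^2=0$. \qed

\head{Proposition 4.3.} {\it Let $H$ be generic, and let $I$ be a branch of 0.1)
on a line segment disjoint from $\Sigma$. Then $\Re I$ either vanishes
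identically on the segment or has $O(d^6+d^3m)$ distinct zeros there.}

\pf Replacing $H$ by $\alpha H+\beta$, we may assume that the segment is real.
Put
\[
S=\Sigma\cup\overline\Sigma,\qquad n=2d^2,\qquad B=2n(n+s),
\]
and let $J$ be the component of $\R-S$ containing the segment. Then $|S|\leq n$
and $4g\leq n$. If $\Re I^{(s)}\equiv0$ on $J$, then $\Re I$ is a polynomial of
degree less than $s$, and we are done.

Otherwise, start from branches over $J$ and form the multivalued functions
\[
\big(\s_0(t),\ \overline{\s_0(\bar t)}\big),\qquad G_0(t)\oplus G_0(\bar t)
\]
on $X=\C-S$. The unitary substitution $(a,b)\mapsto(a+b,\,-i(a-b))/\sqrt2$ makes
both real on $J$. The span of the values of the vector function is then defined
over $\R$ and invariant under monodromy. Restricting to this span, we get a pair
$(\s,G)$. We check that it is admissible.

The hyperbolic metric of $X$ dominates those of $\C-\Sigma$ and
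$\C-\overline\Sigma$. Condition i) is preserved by direct sums and by restriction
to a constant subspace, so it follows from Lemma 4.1.

We have $1/(5n)\leq1/(20g)<\log2/(12g-12)$. By Lemma 4.2, a loop as in ii) acts
on $\C^{4g}$ by an integral matrix $T$ with $(T^q-1)^2=0$. This gives ii).

By i), in sectors at the punctures of $X$ the norm given by $G$ differs from a
constant norm by at most a logarithmic factor. At infinity, $\s$ and its
derivatives decay like a power of $t$, because $s>(m+1)/d$. Near $a\in S$,
formula 4.1) shows that $\s$, viewed in $\C^{4g}$, is a holomorphic vector plus
$\psi_1v_1+\psi_2v_2$. Here $v_1,v_2$ are constant vectors, and
$|t-a|^{s+j}\psi_i^{(j)}$ is bounded in sectors. Each $v_i$ occurs at most once
in a nonzero wedge product. Hence $|t-a|^{2(s+k-1)}W_k$ is bounded in sectors,
which gives iii).

By Theorem 3.1, $\Re I^{(s)}$ has $O(nB)$ zeros on $J$. By Rolle's theorem, $\Re I$
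has at most $s+O(nB)=O(d^6+d^3m)$ zeros there. \qed

{\bf Proof of Theorem 0.2.} We may assume that $d\geq4$ and $I\not\equiv0$.
Enclose the given set in the interior of a triangle ${\cal T}\subset U$ on whose
boundary $I\neq0$.

A compact chain in a level curve which avoids the critical points of $H$ can be
transported to nearby level curves of any nearby polynomial $H'$. Cover
${\cal T}$ by finitely many small discs. Apply this remark to a cycle for each
disc, and to a homology between two such cycles for each overlap. For $H'$ close
to $H$ we obtain an Abelian integral $I_{H'}$ which is holomorphic near
${\cal T}$ and tends to $I$ uniformly as $H'\to H$.

Choose $H'$ generic of degree $d$, with no critical values on $\partial{\cal T}$,
and so close to $H$ that $|I_{H'}-I|<|I|$ on $\partial{\cal T}$. By Proposition
4.3, the increment of $\arg I_{H'}$ along each side is $O(d^6+d^3m)$. The theorem
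follows from the argument principle and Rouch\'e's theorem. \qed

{\bf Proof of Corollary 0.3.} For i), exhaust the interval of the family by
closed segments.

For ii), it suffices to show that there are $O(d^2)$ maximal families of ovals.
Take finitely many of them, and one oval from each. To each chosen oval assign
the closed region which it bounds, with the interiors of the chosen ovals inside
it removed. This region contains a critical point of $H$. Otherwise it would be
an annulus by the Poincar\'e-Hopf theorem, it would be fibered by ovals, and two
of the families would coincide. So the number of families is at most the number
of connected components of the real set $\{H_x=H_y=0\}$. This number is $O(d^2)$
by [Mi].

For iii), extend the branch to the complement of the rays, which is simply
connected. There are at most $(d-1)^2$ rays. A large square cut along them can be
divided into $O(d^2)$ triangles, whose vertices lie on the rays or on the boundary
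of the square. Apply Theorem 0.2 inside each open triangle and on each open edge
not contained in a ray. \qed

\sect{5. Construction of Abelian integrals with many zeros.}

In this section $k$ is a large integer, $n=k^2$, $M\geq1$ is an integer, and
$K=nM$. For $q\geq2$ put $b_j=q^{2j-1}$ and $a_j=q^{2j}$, and define
\[
A(x)=\prod_{j=1}^n\Big(1-\frac x{b_j}\Big),\quad
Q(x)=x^3\prod_{j=1}^n\Big(1-\frac x{a_j}\Big),\quad
R=\frac QA,\quad\psi=\frac{x^n}A.
\]

\head{Lemma 5.1.} {\it For $w>0$ the polynomial $Q-wA$ has exactly $n+1$ real
roots $x_i(w)$, and $R'(x_i)>0$. Its two other roots $z(w)$, $\overline{z(w)}$
satisfy}
\[
\pi/2<\arg z<2\pi/3,\qquad|zR'(z)/R(z)-2|\leq1.
\]

\pf Let $\theta=\arg x\in(0,\pi)$, and let $\beta$ be the sum of the angles under
which the segments $[b_j,a_j]$ are seen from $x$. Then $0<\beta<\pi-\theta$, and
$h=R/x^2$ has argument $\theta+\beta$. So $h$ maps the upper half plane to itself,
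and $h'>0$ on the real axis away from the poles.

The function $R$ is positive exactly on the $n+1$ intervals
$(0,b_1),(a_1,b_2),\dots,(a_n,\infty)$. On each of them it increases from $0$ to
$\infty$ with $R'>0$. Since $Q-wA$ has degree $n+3$, it has one root $z$ in the
upper half plane. At that root
\[
3\theta+\beta=2\pi, \tag*{5.1)}
\]
which gives the bounds on $\theta$. By the Schwarz-Pick lemma,
$|zh'/h|\leq\sin(\theta+\beta)/\sin\theta=-2\cos\theta\leq1$. \qed

\head{Lemma 5.2.} {\it If $n$ exceeds a universal constant, then for suitable $q$
and $w_0>0$ the real part of
\[
J(t)=\int_{w_0}^{w_0+t}\psi(z(w))^M\sqrt{w_0+t-w}\ dw
\]
changes sign at least $cn^2M$ times for $t>0$.}

\pf Put $\z(s)=\log z(e^s)$. By Lemma 5.1, $\z'$ lies in the disc with diameter
$[1/3,1]$. In particular $|z|$ increases from $0$ to $\infty$. Let $s_l$ be the
point where $|z|=q^{l+1/2}$, for $0\leq l\leq L=\lfloor n/10\rfloor$, and put
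$w_0=e^{s_0-1}$. Let $\phi(s)=M\log\psi(z(e^s))$. Then
\[
\phi'=M\z'\sum_j\frac{b_j}{b_j-z},\qquad
\frac1{\z'}=3+\sum_j\frac{b_j}{b_j-z}-\sum_j\frac{a_j}{a_j-z}.
\]
Since $\Re z<0$, we have $|b-z|\geq\max(b,|z|)$ for $b>0$. So for $s\leq s_L$ the
sum $\sum b_j/(b_j-z)$ differs from $n$ by at most
$\sum\min(1,|z|/b_j)\leq n/4$. The derivatives of these sums with respect to $\z$
are dominated by geometric series, and are $O(1)$. Hence, for $s\leq s_L$ and all
$q\geq2$,
\[
|\arg\phi'|\leq\pi/3,\qquad K/4\leq|\phi'|\leq2K,\qquad|\phi''|\leq CK.
\]

For $s_0\leq s\leq s_L$, the substitution $w=e^{s-\tau/K}$ gives
\[
\frac{K^{3/2}J(e^s-w_0)}{e^{\phi(s)+3s/2}}
=\int_0^{K(s-s_0+1)}e^{\phi(s-\tau/K)-\phi(s)-\tau/K}
\sqrt{K(1-e^{-\tau/K})}\ d\tau.
\]
The integrand has modulus at most $e^{-\tau/8}\sqrt\tau$. As $K\to\infty$, its
difference from $e^{-\tau\phi'(s)/K}\sqrt\tau$ tends to zero on bounded sets of
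$\tau$, uniformly in all the other parameters. So the integral equals
$\Gamma(3/2)(\phi'(s)/K)^{-3/2}+o(1)$. For large $n$ it follows that $J\neq0$, and
that a continuous branch of $\arg J$ stays within $\pi$ of $\Im\phi$.

Now fix $n$ and let $q\to\infty$. At $s=s_l$ we have $\beta+\theta\to\pi$ for odd
$l$ and $\beta\to0$ for even $l$. By 5.1), $\theta$ tends to $\pi/2$ and to
$2\pi/3$, respectively. Exactly $j=\lceil l/2\rceil\leq n/10$ of the $b_i$ are
smaller than $|z|$, so
\[
n\pi-\arg\psi=(n-j)(\pi-\theta)+o(1).
\]
The limit is at least $0.45\pi n$ for odd $l$ and at most $\pi n/3$ for even $l$.
For large $q$, therefore, $|\Im\phi(s_{l+1})-\Im\phi(s_l)|\geq K/3$. Thus $\Re J$
changes sign at least $cK$ times on each of $L$ consecutive intervals. \qed

To realize $\Re J$ we use a comb-shaped oval, with a tooth along each real root
$x_i(w)$. The sum over the real roots differs from minus the sum over the two
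complex ones by a polynomial of small degree.

\medskip
{\bf Proof of Theorem 0.4.} For $H=x^2+y^2$, the form $p(x^2+y^2)\,x\,dy$ has
integral $\pi t\,p(t)$. This gives $\lfloor(m-1)/2\rfloor\geq m/4$ sign changes,
which settles the case of bounded $d$. For large $d$ put
$k=\lfloor d/14\rfloor$ and $M=\lfloor m/d\rfloor$. By Lemma 5.2, fix
$0<t_0<\dots<t_N$ at which $\Re J$ has alternating signs, with
$N\geq cn^2M\geq c\,d^3m$.

{\em The Hamiltonian.} In the plane $(x,v)$ put $w=w_0+v^2$ and
\[
P=A(x)\big(Q(x)-wA(x)\big),\qquad
\widetilde H=v^2\big(1+P^2/\e^2\big)+\delta x^2.
\]
For each $v$ the real roots of $P$ are the $b_j$ and the $x_i(w)$, and all of them
are simple.

We claim that for all small $\e,\delta>0$ the origin is the only critical point in
$\{\widetilde H\leq t_N\}$. This is clear on the line $v=0$. At a critical point
with $v\neq0$,
\[
\e^2+P^2=2v^2A^2P,\qquad v^2PP_x=-\e^2\delta x.
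\]
Together with $v^2P^2\leq\e^2t_N$, these equations give
\[
0<P^3\leq2\e^2t_NA^2,\qquad|P_x|\leq2\delta|x|A^2.
\]
Here $v^2\leq t_N$, and $P$ has degree $2n+3$ in $x$ with constant leading
coefficient. So the first inequality keeps $x$ bounded. If such points existed for
a sequence $\e,\delta\to0$, they would accumulate at a multiple real root of $P$.
This proves the claim.

The function $\widetilde H$ is proper and has a nondegenerate minimum at the
origin. Hence its level curves for $0<t\leq t_N$ form one continuous family of
ovals.

{\em The form.} Choose real polynomials with $p_1Q+p_2A=1$, of degrees at most
$n+2$, and put $\Phi=\big(x^n(wp_1+p_2)\big)^M$. On the curve $Q=wA$ we have
$\Phi=\psi^M$.

Let $\Theta(w)$ be the sum of $\psi^M$ over all $n+3$ roots of $Q-wA$. It is a
real polynomial in $w$. As $w\to\infty$, three roots tend to infinity, where
$\psi$ is bounded. The others tend to the $b_j$, where $\psi=wx^n/Q$ grows like
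$w$. So $\deg\Theta\leq M$. Define
\[
F=v^2A\,(Q'-wA')\Big(\frac{\Theta(w)}{n+1}-\Phi\Big),\qquad
\widetilde\omega=-\Big(\int_0^vF\,dv\Big)dx.
\]
Then $d\widetilde\omega=F\,dx\wedge dv$. We have $F=0$ at $x=b_j$, while
$P_x=A(Q'-wA')=A^2R'>0$ at $x=x_i(w)$. Summing over the real roots of $P$, we find
\[
\sum_{P(x,v)=0}\frac F{|P_x|}
=v^2\Big(\Theta(w)-\sum_i\psi(x_i)^M\Big)=2v^2\Re\psi(z(w))^M. \tag*{5.2)}
\]

For fixed $v\neq0$, the set $\{\widetilde H\leq t\}$ is given by
$|P|\leq\e\sqrt{t-v^2-\delta x^2}/|v|$. As the roots are simple, its length is at
most a constant times $\e/|v|$, with the constant independent of $\e$ and $v$.
Since $v^2$ divides $F$, Green's formula and dominated convergence give
\[
\lim_{\e\to0}\frac1\e\int_{\widetilde H=t}\widetilde\omega
=\int_\R\ \sum_{P(x,v)=0}\frac{2F}{|v|\,|P_x|}
\sqrt{\max(t-v^2-\delta x^2,\,0)}\ dv.
\]
By 5.2), the right hand side tends to $4\Re J(t)$ as $\delta\to0$. Fix first
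$\delta$ and then $\e$ so small that the integral of $\widetilde\omega$ has
alternating signs at $t_0,\dots,t_N$.

{\em Reduction of the degrees.} We now use the shear from [L]. The degrees of
$\widetilde H$ in $x$ and $v$ are at most $4n+6$ and $6$. Those of the coefficient
of $\widetilde\omega$ are at most $(2n+2)(M+1)$ and $2M+5$. In both polynomials,
replace each monomial $x^{ik+j}v^l$, with $0\leq j<k$, by
\[
y^ix^j\big((y-x^k)/\eta\big)^l,
\]
which has degree at most $i+j+kl$. We obtain a polynomial $H(x,y)$ of degree at
most $14k\leq d$ and a form $\omega$ of degree at most $14kM\leq m$.

In the coordinates $(x,v)$ defined by $y=x^k+\eta v$, the coefficients of $H$ and
$\omega$ tend to those of $\widetilde H$ and $\widetilde\omega$ as $\eta\to0$. For
small $\eta>0$, the compact family of ovals over $[t_0,t_N]$ therefore persists,
and so do the signs of the integral at $t_0,\dots,t_N$. \qed

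\head{Remark 5.3.} In the proof of Proposition 4.3, $n$ has order $d^2$ and $B$
has order $d^4$ throughout the range $m\leq d^3$. Theorem 0.4 with $m=d^3$ shows
that Theorem 3.1 is sharp for these values. Any improvement of the term $d^6$ must
therefore use more than the admissibility of the system with these $n$ and $B$.

\bigskip
\begin{center}{\bf REFERENCES}\end{center}
\parindent=0pt
\parskip=3pt

{\bf [Aea]}. \ Arnol'd, V. I. et al. Some unsolved problems in the theory of
differential equations and mathematical physics. {\it Russian Math. Surveys} 44
(1989), no. 4, 157--171.

{\bf [AGV]}. \ Arnol'd, V. I.; Gusein-Zade, S. M.; Varchenko, A. N.
{\it Singularities of differentiable maps. Vol. II.} Birkh\"auser, 1988.

{\bf [BD]}. \ Binyamini, G.; Dor, G. A uniform version of the Petrov-Khovanskii
theorem. arXiv:1108.1846.

{\bf [BNY]}. \ Binyamini, G.; Novikov, D.; Yakovenko, S. On the number of zeros of
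Abelian integrals: a constructive solution of the infinitesimal Hilbert sixteenth
problem. {\it Invent. Math.} 181 (2010), 227--289.

{\bf [EKMZ]}. \ Eskin, A.; Kontsevich, M.; M\"oller, M.; Zorich, A. Lower bounds
for Lyapunov exponents of flat bundles on curves. {\it Geom. Topol.} 22 (2018),
2299--2338.

{\bf [FM]}. \ Farb, B.; Margalit, D. {\it A primer on mapping class groups.}
Princeton University Press, 2012.

{\bf [Gr]}. \ Grigoriev, A. Uniform asymptotic bound on the number of zeros of
Abelian integrals. arXiv:math/0305248.

{\bf [I]}. \ Il'yashenko, Yu. The origin of limit cycles under perturbation of the
equation $dw/dz=-R_z/R_w$, where $R(z,w)$ is a polynomial. {\it Math. USSR-Sb.} 7
(1969), 353--364.

{\bf [IY]}. \ Il'yashenko, Yu.; Yakovenko, S. {\it Lectures on analytic
differential equations.} American Mathematical Society, 2008.

{\bf [Kh]}. \ Khovanskii, A. Real analytic manifolds with the property of
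finiteness, and complex Abelian integrals. {\it Funktsional. Anal. i Prilozhen.}
18 (1984), no. 2, 40--50.

{\bf [L]}. \ Lundberg, E. A quartic lower bound for the Hilbert number.
arXiv:2612.01169.

{\bf [Ma]}. \ Marde\v si\'c, P. An explicit bound for the multiplicity of zeros of
generic Abelian integrals. {\it Nonlinearity} 4 (1991), 845--852.

{\bf [Mi]}. \ Milnor, J. On the Betti numbers of real varieties. {\it Proc. Amer.
Math. Soc.} 15 (1964), 275--280.

{\bf [NY]}. \ Novikov, D.; Yakovenko, S. Integral curvatures, oscillation and
rotation of spatial curves around affine subspaces. {\it J. Dynam. Control
Systems} 2 (1996), 157--191.

{\bf [P]}. \ Penner, R. C. Bounds on least dilatations. {\it Proc. Amer. Math.
Soc.} 113 (1991), 443--450.

{\bf [R]}. \ Royden, H. L. Automorphisms and isometries of Teichm\"uller space. In
{\it Advances in the theory of Riemann surfaces}, Ann. of Math. Studies 66 (1971),
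369--383.

{\bf [S]}. \ Schmid, W. Variation of Hodge structure: the singularities of the
period mapping. {\it Invent. Math.} 22 (1973), 211--319.

{\bf [T]}. \ Titchmarsh, E. C. {\it The theory of the Riemann zeta-function.}
Second edition. Oxford University Press, 1986.

{\bf [Var]}. \ Varchenko, A. N. Estimation of the number of zeros of an Abelian
integral depending on a parameter, and limit cycles. {\it Funktsional. Anal. i
Prilozhen.} 18 (1984), no. 2, 14--25.

{\bf [VP]}. \ Voorhoeve, M.; van der Poorten, A. J. Wronskian determinants and the
zeros of certain functions. {\it Indag. Math.} 37 (1975), 417--424.

\end{document}
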